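\documentclass{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\E}{\mathbb E}
\newcommand{\bw}{\mathbf w}\newcommand{\bv}{\mathbf v}\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\e}{\mathrm e}\newcommand{\ind}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Unif}{Unif}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Densities of automatic sequences along polynomials]{Densities of automatic sequences along polynomials:\\ existence and rationality}
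\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every automatic sequence has computable logarithmic densities along the values of any integer polynomial, taken at the integers or at the primes. The same holds along $\floor{n^c}$ and $\floor{p_n^c}$ for every non-integer $c>1$, which contains a conjecture of Adamczewski, Drmota and M\"ullner. We then show that the rationality of the densities is governed by the $p$-adic critical values of the polynomial. In particular, the densities of $k$-automatic sequences along squares, or along $d$-th powers, are all rational if and only if $k$ is a prime power. Along $d$-th powers of primes they are rational in every base.
\end{abstract}

\maketitle

\section{Introduction}

A sequence $a(n)$ is $k$-automatic if a finite automaton computes it from the base-$k$ digits of $n$ (see \cite{AS}). The standard example is the sum of digits modulo $m$, which for $k=m=2$ is the Thue--Morse sequence. For an increasing sequence of integers $(n_\ell)$ we are interested in the \emph{densities} and the \emph{logarithmic densities}
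\[
d(a(n_\ell),\alpha)=\lim_{x\to\infty}\frac1x\sum_{\ell\le x}\ind_{[a(n_\ell)=\alpha]},\qquad
d_{\log}(a(n_\ell),\alpha)=\lim_{x\to\infty}\frac1{\log x}\sum_{\ell\le x}\frac1\ell\ind_{[a(n_\ell)=\alpha]}.
\]
For $n_\ell=\ell$, Cobham \cite{Co} showed that the second limit always exists and that the first is rational when it exists.

The study of sparse subsequences goes back to Gelfond \cite{Ge}, who asked about the sum of digits of the primes $p_n$ and of polynomial values. Mauduit and Rivat settled the cases of primes \cite{MR10} and squares \cite{MR09}. Building on \cite{Mu}, Adamczewski, Drmota and M\"ullner \cite{ADM} proved that \emph{every} automatic sequence has computable logarithmic densities along primes and along squares. They showed that the densities along primes are rational, and that those along squares are rational if $k$ is a prime power. They left open whether this holds in other bases. They also conjectured that passing to the subsequence $\floor{n^c}$ does not affect (logarithmic) densities for $1<c<2$; the range $c<7/5$ is covered by \cite{DDM}.

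More is known for special sequences. Spiegelhofer treated the Thue--Morse sequence along $\floor{n^c}$ for $c<2$ \cite{Sp20} and along cubes \cite{Sp23}. The sum of digits was treated along polynomials in large bases \cite{DMR} and along squares of primes in large prime bases \cite{DR}. Synchronizing sequences along $\floor{n^c}$ are the subject of \cite{DDMSS}. Recently M\"ullner and Shubin \cite{MS} obtained level of distribution $1$ for the uniform parts of automatic sequences. They also report a largely AI-generated preprint that claims to solve Gelfond's polynomial problem. We have not seen that preprint. It may overlap with Theorem~\ref{th_sum} below, and we claim no priority for Gelfond's problem itself.

Throughout, $P\in\Z[x]$ has degree at least $2$ and $P(\N)\subseteq\N$, and $c>1$ is not an integer. The \emph{components} of an automatic sequence are the primitive and prolongable sequences attached to it in \cite{ADM}; see Section~\ref{sec_aut}.

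\begin{theorem}\label{th_poly}
Let $a(n)$ be an automatic sequence. Then $d_{\log}(a(P(n)),\alpha)$ and $d_{\log}(a(P(p_n)),\alpha)$ exist and are computable. Along either subsequence every component of $a$ has a density of $\alpha$, and $a$ has one if and only if these agree.
\end{theorem}

\begin{theorem}\label{th_PS}
Let $a(n)$ be an automatic sequence. Then
\[
d_{\log}(a(\floor{n^c}),\alpha)=d_{\log}(a(\floor{p_n^c}),\alpha)=d_{\log}(a(n),\alpha).
\]
If one of the three corresponding densities exists, then so do the other two.
\end{theorem}

We turn to the arithmetic nature of the densities. A \emph{critical point} is a zero $\xi\in\Z_p$ of $P'$, where $p$ is a prime factor of $k$. We call it \emph{harmless} if $k$ is a power of $p$ and, in addition, either $P(\xi)\in\Q$ or every finite word occurs in the base-$p$ expansion of $P(\xi)$.

\begin{theorem}\label{th_rat}
Let $k\ge2$.
\begin{itemize}
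\item[(i)] If all critical points are harmless, then $d(a(P(n)),\alpha)$ is rational for every $k$-automatic sequence for which it exists.
\item[(ii)] Suppose that all complex zeros of $P'$ have the same multiplicity. If some critical point is not harmless, then there is a synchronizing $k$-automatic sequence for which some density $d(a(P(n)),\alpha)$ is irrational.
\end{itemize}
Both statements hold along $P(p_n)$ if only the critical points in $\Z_p^\times$ are taken into account.
\end{theorem}

The assumption in (ii) holds for pure powers, for all $P$ of degree $2$ or $3$, and whenever $P'$ is squarefree. Thus the restriction on the base in \cite{ADM} is exactly the right one.

\begin{corollary}\label{cor_pow}
Let $d\ge2$. The densities of $k$-automatic sequences along $n^d$, where they exist, are all rational if and only if $k$ is a prime power. Along $p_n^d$ they are rational for every $k$.
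\end{corollary}

Example~\ref{ex_six} gives an explicit sequence in base $6$ with irrational densities along squares. In prime bases the question can be equivalent to a problem of Borel type. For instance, the densities of $7$-automatic sequences along $n^3-6n+6$ are all rational if and only if every word occurs in each of the $7$-adic expansions of $6\pm4\sqrt2$. We have not been able to remove the assumption on multiplicities in (ii), nor to prove that the irrational densities are transcendental.

The analytic input to all three theorems is the following estimate.

\begin{theorem}\label{th_sum}
Let $u$ be a complex-valued automatic sequence such that $\sum_{n\le x}u(n)g(n)=o(x)$ for every periodic $g$. Let $F_0(x)=P(x)$ or $F_0(x)=x^c$. Then there is $\eta>0$ such that
\[
\sum_{n\le x}u(\floor{F_0(n)})\ll x^{1-\eta}\qquad\text{and}\qquad\sum_{n\le x}\Lambda(n)u(\floor{F_0(n)})\ll x^{1-\eta}.
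\]
\end{theorem}

Discarding digits by differencing is due to Mauduit and Rivat. Spiegelhofer \cite{Sp20} iterated this for linear arguments, with shifts supplied by Diophantine approximation, until only a Gowers norm remains; see also \cite{Sp23,MS}. We follow this plan, but first lower the degree of the argument, one digit block at a time. Each block receives its own direction, and each direction is later split into many new ones on a much smaller scale. The induction resembles Bergelson's PET induction \cite{Be}.

\subsection{Plan of the paper}
Sections~\ref{sec_aut} and~\ref{sec_dio} collect facts on automatic sequences and on polynomials modulo one. Section~\ref{sec_blocks} contains the induction just described, and Section~\ref{sec_sum} the proof of Theorem~\ref{th_sum}. Theorems~\ref{th_poly} and~\ref{th_PS} are proved in Section~\ref{sec_comp}, and Theorem~\ref{th_rat} in Section~\ref{sec_rat}.

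\subsection{Notation}
We write $\e(x)=\exp(2\pi ix)$, $[X]=\{1,\dots,\floor X\}$, and $\norm x$ for the distance to the nearest integer. The symbol $\E$ denotes an average and $\Lambda$ is the von Mangoldt function. The coefficient of $\bx^\mu$ in a polynomial $R$ is $R_\mu$. We put $\Z_k=\prod_{p\mid k}\Z_p$.

Given a large parameter $N$, a property holds for \emph{most} elements of a set if it fails for a proportion $O(N^{-\eta})$ of them. Exponents such as $\eps,\eta,\kappa$ are positive. Like the implied constants, they depend only on the fixed data.

\section{Automatic sequences}\label{sec_aut}

We write $[\bw]_k$ for the value of a word and $(n)_k^L$ for the word of length $L$ with value $n\bmod k^L$. Automata read the most significant digit first and ignore leading zeros. Two words are \emph{equivalent} if they induce the same map on the states. There are finitely many classes, and they are compatible with concatenation.

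An automatic sequence is \emph{primitive and prolongable} if it is produced by a strongly connected automaton whose initial state is fixed by $0$. It is \emph{synchronizing} if it is produced by an automaton in which some word sends all states to the same state. Digits above an occurrence of this word are irrelevant. Hence a synchronizing sequence extends to a locally constant function on an open subset of $\Z_k$ of full Haar measure.

\begin{proposition}[{\cite[Theorem 1.1 and its proof]{ADM}}]\label{pr_transfer}
Given a $k$-automatic sequence $a$, one can compute primitive and prolongable sequences $a_1,\dots,a_r$, automatic in a power of $k$, and numbers $\varrho_i>0$ with the following property. Let $(n_\ell)$ be strictly increasing and regularly varying, and suppose that all primitive and prolongable automatic sequences have densities along it. Then
\[
d_{\log}(a(n_\ell),\alpha)=\sum_i\varrho_i\,d(a_i(n_\ell),\alpha).
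\]
Moreover, $d(a(n_\ell),\alpha)$ exists if and only if the $d(a_i(n_\ell),\alpha)$ coincide, and it is then their common value.
\end{proposition}

We call the $a_i$ the components of $a$. The next statement comes from M\"ullner's description of primitive sequences as group extensions of synchronizing ones, by averaging over cosets. See \cite{Mu}, \cite[Sections 6 and 7]{ADM}, \cite{BKM} and \cite[Section 1.3.2]{MS}.

\begin{proposition}\label{pr_dec}
Let $a$ be primitive and prolongable. After replacing $k$ by a power, one can effectively write
\[
\ind_{[a(n)=\alpha]}=f_{n\bmod h}(n)+u(n),
\]
where $(h,k)=1$, the $f_j$ are rational-valued synchronizing $k$-automatic sequences, and $u$ satisfies the assumptions of Theorem~\ref{th_sum}.
\end{proposition}

We use the standard properties of the Gowers norms $U^s$; see \cite[Chapter 11]{TV}.

\begin{lemma}\label{le_gowers}
Let $u$ be $k$-automatic and as in Theorem~\ref{th_sum}. Fix $s\ge2$ and words $\bv,\bv'$. For $M=k^\sigma$ define $\psi(j)=u([\bv\,(j)_k^\sigma\,\bv']_k)$. Then $\norm\psi_{U^s(\Z/M\Z)}\ll M^{-\eta}$ for some $\eta>0$.
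\end{lemma}

\begin{proof}
By \cite[Theorem A]{BKM} we have $\norm u_{U^s[N]}\ll N^{-\eta}$. By \cite[Section 2]{BKM} the same holds, with a smaller $\eta$, for $u$ times the indicator function of any progression in $[N]$. Cut $\{0,\dots,M-1\}$ into three intervals of diameter less than $M/2$. A cube modulo $M$ with all vertices in one of them is a cube in $\Z$. The map $j\mapsto[\bv(j)_k^\sigma\bv']_k$ sends each interval affinely onto a progression of integers of size $O(M)$. The claim follows from the triangle inequality.
\end{proof}

\section{Polynomials modulo one}\label{sec_dio}

In this section $N$ is large. We start with a form of Weyl's inequality.

\begin{lemma}[{\cite[Proposition 4.3 and Lemma 4.5]{GT}}]\label{le_weyl}
For every $d$ there is $C$ with the following property. Let $R$ be a real polynomial of degree at most $d$, let $0<\rho<1/2$ and let $X\ge\rho^{-C}$.
\begin{itemize}
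\item[(i)] If $|\E_{x\in[X]}\e(R(x))|\ge\rho$, there is $1\le q\le\rho^{-C}$ with $\norm{qR_j}\le\rho^{-C}X^{-j}$ for all $j\ge1$.
\item[(ii)] If $\norm{R(x)}\le\delta\le\rho^C$ for at least $\rho X$ values $x\in[X]$, there is $1\le q\le\rho^{-C}$ with $\norm{qR_j}\le\delta\rho^{-C}X^{-j}$ for all $j\ge0$.
\end{itemize}
\end{lemma}

The case $j=0$ of (ii) follows from the others by evaluating $R$ at one of the given points.

\begin{lemma}\label{le_nc}
Fix $d,m$ and $\kappa>0$. Let $R$ be a real polynomial of degree at most $d$ in $m$ variables, let $X_1,\dots,X_m\ge N^\kappa$ and let $0<\delta\le N^{-\kappa}$. Suppose that for some $\mu$, possibly $\mu=0$,
\[
\norm{qR_\mu}\ge N^\kappa\delta\,X_1^{-\mu_1}\cdots X_m^{-\mu_m}\qquad(1\le q\le N^\kappa).
\]
Then $\norm{R(\bx)}>\delta$ outside a proportion $N^{-\eta}$ of $\prod[X_i]$, where $\eta=\eta(d,m,\kappa)>0$.
\end{lemma}

\begin{proof}
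Suppose that $\norm R\le\delta$ on a proportion $\rho=N^{-\eta}$. Apply Lemma~\ref{le_weyl}(ii) in the last variable and pigeonhole on $q$. For some $q\le\rho^{-O(1)}$, the coefficient of $x_m^{\mu_m}$ in $qR$ is then within $\delta\rho^{-O(1)}X_m^{-\mu_m}$ of an integer for a proportion $\rho^{O(1)}$ of the remaining variables. After $m$ such steps we obtain $\norm{qR_\mu}\le\delta\rho^{-O(1)}\prod X_i^{-\mu_i}$ with $q\le\rho^{-O(1)}$. This is impossible if $\eta$ is small.
\end{proof}

We will apply this lemma to families of polynomials indexed by boundedly many integers of size at most $N^\eps$ and by $O(\log N)$ further choices. For small enough $\eps$, the conclusion then holds for the whole family at most points $\bx$. This union bound will be used without comment.

\begin{lemma}\label{le_rec}
Fix integers $e,r\ge1$ and $\kappa>0$, and let $\ell>0$ be small in terms of these. Let $U\ge N^\kappa$ and $\alpha_1,\dots,\alpha_r\in\mathbb R$. There is a probability measure on
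\[
\{h\in[U]:\norm{\alpha_ih^e}\le N^{-\ell}\text{ for all }i\}
\]
with the following property. Suppose that $\xi\in\mathbb R$ satisfies
\begin{equation}\label{eq_xi}
\Big\|q\xi+\sum_ib_i\alpha_i\Big\|\ge N^\kappa/U\qquad(1\le q\le N^\kappa,\ |b_i|\le N^\kappa),
\end{equation}
where for $e\ge2$ this is required only for $b_1=\dots=b_r=0$. Then, for every $\delta>0$, the event $\norm{\xi h}\le\delta$ has probability $O(\delta+N^{-\ell})$.
\end{lemma}

\begin{proof}
We normalize the weight $W(h)=\prod_i\max(0,1-N^\ell\norm{\alpha_ih^e})$.

By the simultaneous version of Heilbronn's theorem (see \cite{Ba}), there is $V=N^{O_{e,r}(\ell)}$ such that any $r$ real numbers $\alpha_i'$ admit $v\in[V]$ with $\norm{\alpha_i'v^e}\le N^{-\ell}/2$ for all $i$. Take $\alpha_i'=\alpha_iy^e$ for each $y\in[U/V]$. Each product $yv$ arises at most $V$ times, so $\E_{h\in[U]}W(h)\gg V^{-2}$.

The Fourier coefficients of $\max(0,1-N^\ell\norm z)$ are non-negative with sum $1$, and the frequencies above $N^{\kappa/2}$ contribute $O(N^{\ell-\kappa/2})$. Let $1\le j\le N^{\kappa/2}$ and $|b_i|\le N^{\kappa/2}$. The linear coefficient of $j\xi h+\sum b_i\alpha_ih^e$ is $j\xi$ if $e\ge2$, and $j\xi+\sum b_i\alpha_i$ if $e=1$. Hence \eqref{eq_xi} and Lemma~\ref{le_weyl}(i) give
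\[
\E_{h\in[U]}W(h)\e(j\xi h)\ll N^{-\eta}+N^{\ell-\kappa/2},\qquad\eta=\eta(e,\kappa).
\]
For small $\ell$ this is $O(N^{-2\ell}\,\E W)$. We conclude by the Erd\H os--Tur\'an inequality.
\end{proof}

\begin{lemma}\label{le_vdc}
Fix $C$ and a non-integer $\theta>0$. If $N^{-1/8}\le|\xi|N^\theta\le N^C$, then $\norm{\xi n^\theta}\ge N^{-1/5}$ for most $n\in[N,3N]$.
\end{lemma}

\begin{proof}
Put $T=|\xi|N^\theta$. If $T\le N^{1/10}$, monotonicity shows that there are $O((T+1)(N^{4/5}/T+1))$ exceptions. Otherwise van der Corput's derivative tests \cite[Chapter 2]{GK} give $\sum_n\e(j\xi n^\theta)\ll N^{1-\eta}$ for $1\le j\le N$, and we apply the Erd\H os--Tur\'an inequality.
\end{proof}

\section{A structural result for products of digit blocks}\label{sec_blocks}

We fix an automaton in base $k$ and a degree $d$. In this section the large parameter is $X$.

A \emph{block} of length $L\ge1$ is a function
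\[
G(\bx)=\chi\big((\floor{k^L\phi(\bx)})_k^L\big)\qquad(\bx\in\Z^m).
\]
Here the \emph{phase} $\phi$ is a real polynomial of degree at most $d$, and $\chi$ is a function of the equivalence class of a word with $|\chi|\le1$. Thus $G$ reads the first $L$ digits of the fractional part of $\phi$.

Blocks can be \emph{cut}. If we divide the word into boundedly many factors and sort by their classes, then $G$ becomes a sum of boundedly many products of shorter blocks. The factor of length $L'$ that follows the first $j$ letters has phase $k^j\phi$, and $j+L'\le L$.

\begin{definition}
An \emph{$(X,C,\eps)$-system} consists of variables $x_1,\dots,x_m$ with \emph{types} $e_i\in\{0,\dots,d\}$, real numbers $\beta_1,\dots,\beta_m,\gamma$, and at most $C$ blocks of length at most $C\log X$, each attached to one variable. We require two conditions.
\begin{itemize}
\item[(S)] If a block of length $L$ and phase $\phi$ is attached to $x_i$, then $\norm{\phi_\mu}\le Ck^{-L}X^{-|\mu|}$ whenever $\mu_i>e_i$.
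\item[(F)] We have $\norm{q\beta_i+b\theta}\ge X^{-1/2}$ for all $i$, all $\theta\in\Theta_i$ and all integers $1\le q\le X^\eps$, $|b|\le X^\eps$.
\end{itemize}
Here $\Theta_i=\{0\}$ if $e_i=0$. Otherwise $\Theta_i$ consists of $0$ and the numbers $k^j\partial_i\phi(0)$, $0\le j<L$, for the blocks attached to $x_i$.
\end{definition}

Condition (S) says that a block attached to $x_i$ behaves as if it had degree $e_i$ in $x_i$. Condition (F) says that $\beta_i$ is independent of the slope of such a block at each single digit position.

\begin{proposition}\label{pr_blocks}
Fix $m$, the types, $C$ and $\eps$. There are $s\ge2$ and $\eta>0$ such that, for every $(X,C,\eps)$-system, every $M\le X^\eta$ and every function $\Psi$ on $\Z/M\Z$ with $|\Psi|\le1$,
\begin{equation}\label{eq_avg}
\E_{\bx\in[X]^m}\Psi\Big(\Big\lfloor M\Big(\gamma+\sum_i\beta_ix_i\Big)\Big\rfloor\Big)\prod_GG(\bx)\ll\norm\Psi_{U^s(\Z/M\Z)}+X^{-\eta}.
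\end{equation}
\end{proposition}

\begin{proof}
Let $m_e$ be the number of variables of type $e$. We use induction on $(m_d,\dots,m_1)$ in the lexicographic order, which is a well-order, and prove the statement for all $m_0,C,\eps$ at once. Put $U=\floor{X^{3/4}}$.

\smallskip
\emph{All types are $0$.} We replace $\bx$ by $\bx+\bz$ and average over $\bz\in[U]^m$. Consider a block attached to $x_i$ on a line in direction $i$ inside $[2X]^m$. By (S), its phase is congruent modulo $1$ to a constant plus a polynomial of size $O(k^{-L})$. The block therefore changes its value $O(1)$ times on the line, and we may put $z_i=0$ in it. These changes cost $O(U/X)$.

For fixed $\bx$, every block is now independent of one of the $z_i$. After $m$ applications of the Cauchy--Schwarz inequality, the $2^m$-th power of the modulus of the average over $\bz$ is at most
\[
\E_{\bz^0,\bz^1\in[U]^m}\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}\Psi\Big(\Big\lfloor M\Big(\gamma'+\sum_i\beta_iz_i^{\omega_i}\Big)\Big\rfloor\Big),
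\]
where $\mathcal C$ is complex conjugation. By (F) and the Erd\H os--Tur\'an inequality, $(\beta_iz)_{z\in[U]}$ has discrepancy $\Delta\ll X^{-\eps}+X^{-1/5}$. The product has $O(M)$ jumps as a function of each of the $2m$ quantities $\beta_iz_i^0,\beta_iz_i^1$ modulo $1$. We may thus replace them by independent uniform elements of $[0,1)$, with error $O(M\Delta)$.

Write each of these as $(j+\vartheta)/M$ with $j\in\{0,\dots,M-1\}$ and $\vartheta\in[0,1)$. For fixed $\vartheta$'s we obtain a Gowers inner product of translates of $\Psi$, whose modulus is at most $\norm\Psi_{U^m}^{2^m}$. This proves \eqref{eq_avg}.

\smallskip
Now let $t=x_1$ have type $e\ge1$, and call the other variables $\by=(y_2,\dots,y_m)$. We may assume that some block is attached to $t$, since otherwise we can give $t$ type $0$. We will replace $t$ by boundedly many variables of type $e-1$.

\smallskip
\emph{Step 1: shortening the other variables.} For $\by^0\in[X]^{m-1}$ and $\bw\in[U]^{m-1}$ we substitute $y_i^0+w_iy_i$ for $y_i$. Let $\phi_{r,\mu}$ denote the coefficient of $t^r\by^\mu$ in a phase after this substitution. There is $\eps_1>0$ such that, for most $(\by^0,\bw)$, every block attached to $t$ satisfies
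\begin{equation}\label{eq_F1}
\Big\|q\beta_1+k^j\sum_\mu b_\mu\phi_{1,\mu}\Big\|\ge X^{-2/3}\qquad(0\le j<L,\ 1\le q\le X^{\eps_1},\ |b_\mu|\le X^{\eps_1}).
\end{equation}
Indeed, the expression inside the norm is a polynomial in $(\by^0,\bw)$. Since $\phi_{1,\mu}$ is divisible by $\bw^\mu$, its constant term is $q\beta_1+b_0\theta$ with $\theta\in\Theta_1$. By (F), Lemma~\ref{le_nc} applies to this term.

Let $\ell\le1/8$ be admissible in Lemma~\ref{le_rec} for $\kappa=\min(\eps_1/2,1/20)$ and $r=(d+1)^m$, and put $Z=\floor{X^{\ell/(2d)}}$.

For $i\ge2$, the substitution turns the expression in (F) into $w_i(q\beta_i+bk^j\partial_i\phi(0,\by^0))$, where $\phi$ is the original phase, or into $w_iq\beta_i$. The coefficient of the monomial $w_i$ is the original expression, and $w_i$ ranges up to $X^{3/4}$. By Lemma~\ref{le_nc} there is $\eps_2>0$ such that, for most $(\by^0,\bw)$, these new expressions satisfy
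\begin{equation}\label{eq_F2}
\norm{w_i\big(q\beta_i+bk^j\partial_i\phi(0,\by^0)\big)}\ge Z^{-1/4}\qquad(1\le q\le X^{\eps_2},\ |b|\le X^{\eps_2}),
\end{equation}
with $b=0$ if $e_i=0$.

Up to $O(UZ/X)$, the left side of \eqref{eq_avg} is the mean over $(\by^0,\bw)$ of the new averages over $(t,\by)\in[X]\times[Z]^{m-1}$. So we may fix $(\by^0,\bw)$ satisfying \eqref{eq_F1} and \eqref{eq_F2}.

\smallskip
\emph{Step 2: a direction for each piece.} We cut the blocks attached to $t$ into $J=O(1)$ pieces whose lengths satisfy $k^L\le X^{\ell/2}$. It suffices to treat one of the resulting products.

Let $\phi$ and $L$ now be the phase and the length of the $\nu$-th piece. We apply Lemma~\ref{le_rec} to the numbers $\phi_{e,\mu}$. Let $1\le q\le X^\kappa$, $|b|\le X^\kappa$ and $0\le j<L$, with $b=0$ if $e=1$. By \eqref{eq_F1}, the number $\xi=q\beta_1+bk^j\phi_{1,0}$ satisfies \eqref{eq_xi}. A union bound gives $\eps_3>0$ and $h_\nu\in[U]$ with
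\begin{gather}
\norm{h_\nu^e\phi_{e,\mu}}\le X^{-\ell}\le k^{-L}Z^{-d}\quad\text{for all }\mu,\label{eq_kill}\\
\norm{h_\nu(q\beta_1+bk^j\phi_{1,0})}\ge Z^{-1/4}\qquad(0\le j<L,\ 1\le q\le X^{\eps_3},\ |b|\le X^{\eps_3}),\label{eq_F3}
\end{gather}
again with $b=0$ if $e=1$.

\smallskip
\emph{Step 3: the new system.} We substitute $t=t^0+h_1z_1+\dots+h_Jz_J$ and average over $t^0\in[X]$ and $\bz\in[Z]^J$, at the cost $O(UZ/X)$. We give $z_\nu$ type $e-1$ and attach the $\nu$-th piece to it. The variables $y_i$ keep their types and their blocks. We claim that for most $t^0$ this is a $(Z,C',\eps')$-system, with $C'$ and $\eps'$ depending only on the fixed data.

We first check (S). Cutting preserves (S), because $k^{j-L}\le k^{-L'}$. In Steps 1 and 3, each original variable was replaced by an integral affine form with constant term $O(X)$ and other coefficients $O(X/Z)$. Hence an original monomial covered by (S) contributes $O(k^{-L}Z^{-g})$ modulo $1$ to each new monomial of degree $g$.

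For a block attached to $y_i$, only such monomials contribute to terms of degree greater than $e_i$ in $y_i$. For the $\nu$-th piece, the only other contributions of degree at least $e$ in $z_\nu$ are the terms $h_\nu^e\phi_{e,\mu}z_\nu^e\by^\mu$. These are covered by \eqref{eq_kill}.

Next, each expression occurring in (F) for the new system is a polynomial in $t^0$. Its constant term is one of the expressions in \eqref{eq_F2} or \eqref{eq_F3}. Lemma~\ref{le_nc} with $\delta=Z^{-1/2}$ therefore gives (F) for most $t^0$.

The new system has one variable of type $e$ fewer, and the same number of variables of each higher type. There are only boundedly many possibilities for $J$, and the Gowers norms increase with $s$. The induction hypothesis completes the proof.
\end{proof}

\section{The subsequences along polynomials and primes}\label{sec_sum}

In this section we prove Theorem~\ref{th_sum}. We assume $|u|\le1$ and let $g$ be $\deg P$ or $c$. Let $N$ be large, $1\le Y\le N$ and $m,m'\in[Y,2Y]$. Put
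\[
F(x)=F_0(mx),\qquad\widetilde F(x)=F_0(m'x),\qquad D=Y^gN^{g-1},
\]
so that $F'\asymp D$ and $F''\ll D/N$ on $[N,3N]$. We choose powers of $k$, depending only on $Y$ and $N$,
\[
K_0\asymp DN^{1/20},\qquad K\asymp DN^{1/10},\qquad\widetilde K\asymp DN,
\]
with $\widetilde F<\widetilde K$ on $[N,3N]$.

We treat two cases together. In the \emph{linear case}, $v(n)=1$ and $\mathcal H$ is the set of functions $F/k^\lambda$ with $1\le k^\lambda\le K_0$. In the \emph{bilinear case}, $v(n)=\overline{u(\floor{\widetilde F(n)})}$ and $\mathcal H$ also contains the functions $\widetilde F/k^\lambda$ with $1\le k^\lambda\le\widetilde K$.

\subsection{Reduction to a Diophantine condition}

\begin{proposition}\label{pr_local}
Fix $\eps>0$. Suppose that all but $O(N^{1-\eps})$ integers $n\in[N,3N]$ satisfy
\begin{equation}\label{eq_H}
\norm{qF'(n)/K+bH'(n)}\ge N^{-1/5}\qquad(H\in\mathcal H,\ 1\le q\le N^\eps,\ |b|\le N^\eps).
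\end{equation}
Then there is $\eta>0$ such that $S=\sum_{n\in I}u(\floor{F(n)})v(n)\ll N^{1-\eta}$ for every interval $I\subseteq[N,2N]$.
\end{proposition}

\begin{proof}
Let $M=k^\sigma\le N^{1/100}$ and $1\le R\le M$ be chosen later. We cut $[N,2N]$ into intervals of length $\asymp N^{1/2}$. On each of them let $h$ be the integer nearest to $K/(MF'(x_0))$, where $x_0$ is the left endpoint. Then $hR\ll N^{1/10}$ and
\begin{equation}\label{eq_shift}
F(n+hr)=F(n)+rK/M+O(RD)\qquad(r\in[R]).
\end{equation}
We replace $n$ by $n+hr$ in $S$ and average over $r\in[R]$, with error $O(N^{3/5})$.

Cut the expansion of $\floor{F(n+hr)}$ into four words $\bw_3\bw_2\bw_1\bw_0$ at the places of value $K$, $K/M$ and $K_0$. By \eqref{eq_shift}, the words $\bw_3$ and $\bw_1$ do not depend on $r$, and $\bw_2=(\floor{MF(n)/K}+r)_k^\sigma$, unless
\[
\norm{F(n)/K_0}\ll RN^{-1/20}\qquad\text{or}\qquad\norm{F(n)/K}\le R/M.
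\]
The derivatives of $F/K_0$ and $F/K$ have order $N^{-1/20}$ and $N^{-1/10}$. So the exceptional $n$ have proportion $O(N^{-1/25}+R/M)$.

We sort by the classes of $\bw_3,\bw_1,\bw_0$ and apply the Cauchy--Schwarz inequality in $n$. This gives
\begin{equation}\label{eq_cs}
\frac{|S|^2}{N^2}\ll\E_{r,r'\in[R]}\Big|\E_{N\le n\le2N}\Psi_{r,r'}(\floor{MF(n)/K})\,G(n+hr)\overline{G(n+hr')}\Big|+\frac RM+N^{-1/25}.
\end{equation}
Here $\Psi_{r,r'}(j)=\psi(j+r)\overline{\psi(j+r')}$, where $\psi$ is one of boundedly many functions as in Lemma~\ref{le_gowers}. The function $G(x)$ is $v(x)$ times the indicator function of a class for the digits of $\floor{F(x)}$ below the place $K_0$.

Fix $r,r'$ and put $X=\floor{N^{1/100}}$. Within each of the short intervals we replace $n$ by $n+wt$ and average over $w\in[N^{1/4}]$ and $t\in[X]$, with error $O(N^{-1/5})$. If $F_0=P$, then as a function of $t$ the last two factors in \eqref{eq_cs} form a product of at most four blocks. Their phases are $F(n+hr+wt)/K_0$, $\widetilde F(n+hr+wt)/\widetilde K$ and the same with $r'$.

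If $F_0=x^c$, we first replace $F$ and $\widetilde F$ in these factors by Taylor polynomials in $t$ of a fixed degree $d=d(c)$, with error $O(1/N)$. By Lemma~\ref{le_vdc} with $\theta=c$, this leaves the integer parts unchanged for most $(n,w,t)$.

We give $t$ type $d$, where $d=\deg P$ in the polynomial case, so that (S) is void. We put $\beta=wF'(n)/K$ and $\gamma=F(n)/K$. The expressions in (F) are
\[
w\big(qF'(n)/K+bH'(n+hr)\big)\qquad(H\in\mathcal H)
\]
and the same with $r'$. For most $n$, both $n+hr$ and $n+hr'$ satisfy \eqref{eq_H}. Moreover $F'(n+hr)/K=F'(n)/K+O(1/N)$. Since $w$ ranges up to $N^{1/4}$, Lemma~\ref{le_nc} in the variable $w$ shows that (F) holds for most $(n,w)$, with an exponent $\eps'$ independent of $M$ and $R$.

Finally, $F(n+wt)/K=\gamma+\beta t+O(N^{-1/2})$. By the discrepancy bound that follows from (F), dropping this error changes the argument of $\Psi_{r,r'}$ for a proportion $O(MX^{-\eps'}+MX^{-1/5})$ of the $t$.

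Let $s$ be given by Proposition~\ref{pr_blocks}, and take $M\asymp N^{\eta_1}$ with $\eta_1>0$ sufficiently small. Then the inner average in \eqref{eq_cs} is $\ll\norm{\Psi_{r,r'}}_{U^s}+N^{-\eta_2}$ for some $\eta_2>0$. Each residue $r-r'$ modulo $M$ has probability at most $1/R$. By Lemma~\ref{le_gowers} there is therefore $\eta_3\in(0,1)$ with
\[
\E_{r,r'}\norm{\Psi_{r,r'}}_{U^s}^{2^s}\le\frac MR\norm\psi_{U^{s+1}}^{2^{s+1}}\ll\frac{M^{1-\eta_3}}R.
\]
It remains to choose $R=\floor{M^{1-\eta_3/2}}$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{th_sum}}

\begin{lemma}\label{le_H}
Fix $\kappa_0>0$. For some $\eps>0$, the assumption of Proposition~\ref{pr_local} holds
\begin{itemize}
\item[(i)] in the linear case, for every $m=Y\le N^{1/(100g)}$;
\item[(ii)] in the bilinear case, for most pairs $(m,m')$, provided that $Y\gg N^{\kappa_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
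By a union bound, and Markov's inequality in (ii), we may fix $q,b,\lambda$. For $H=F/k^\lambda$ the expression in \eqref{eq_H} is $\xi F'(n)$ with $\xi=q/K+b/k^\lambda$. The integer $K\xi$ is congruent to $q$ modulo $K/K_0\asymp N^{1/20}$. Hence
\begin{equation}\label{eq_gap}
\norm{q'\xi}\ge1/K\qquad\text{for }1\le q'\le N^{1/30},
\end{equation}
if $\eps$ is small. For $H=\widetilde F/k^\lambda$ we put $\xi=q/K$, which also satisfies \eqref{eq_gap}.

Let $F_0=P$. In (ii) the expression in \eqref{eq_H} is a polynomial in $(m,m',n)$, in which $m^gn^{g-1}$ has coefficient $gP_g\xi$. Since $1/K\asymp N^{-1/10}Y^{-g}N^{1-g}$, Lemma~\ref{le_nc} applies with $\delta=N^{-1/5}$. In (i) we apply it in the variable $n$ alone, to the coefficient $gP_gm^g\xi$, using $m^g\le N^{1/100}$.

Let $F_0=x^c$. The expression in \eqref{eq_H} has the form $\zeta n^{c-1}$ with $|\zeta|\le N^{O(1)}$. By Lemma~\ref{le_vdc} it suffices to have $|\zeta|N^{c-1}\ge N^{-1/8}$. For $H=F/k^\lambda$ this follows from \eqref{eq_gap}. For $H=\widetilde F/k^\lambda$ and fixed $m'$, the quantity $\zeta N^{c-1}$ has derivative $\gg N^{-1/10}/Y$ in $m$. This leaves $O(1+YN^{-1/40})$ exceptional values of $m$.
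\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_sum}]
Write $A(n)=u(\floor{F_0(n)})$. The first estimate follows from Proposition~\ref{pr_local} and Lemma~\ref{le_H}(i) with $m=1$, by a dyadic decomposition.

For the second we use Vaughan's identity \cite[Section 13.4]{IK} with both parameters equal to $x^{\kappa_0}$, where $\kappa_0=1/(1000g)$. Up to factors $x^{o(1)}$ and trivial terms, we have to save a power of $x$ in two kinds of sums of $A(mn)$ over $m\asymp Y$, $n\asymp N$, $mn\le x$, where $YN\ge x^{9/10}$.

In the sums of type I we have $m\le x^{2\kappa_0}$, and $n$ runs over an interval with weight $1$. They are covered by Proposition~\ref{pr_local} and Lemma~\ref{le_H}(i).

In the sums of type II both variables carry bounded weights, and by symmetry $x^{\kappa_0}\ll Y\le N$. By the Cauchy--Schwarz inequality the square of such a sum is
\[
\ll N\sum_{m,m'}\Big|\sum_{n\in I(m,m')}A(mn)\overline{A(m'n)}\Big|
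\]
with intervals $I(m,m')\subseteq[N,2N]$. This is $\ll Y^2N^{2-\eta}$ by Proposition~\ref{pr_local} and Lemma~\ref{le_H}(ii).
\end{proof}

\section{Existence and computability of the densities}\label{sec_comp}

Let $\mu=\prod_{p\mid k}\mu_p$ be the image under $P$ of the Haar probability measure on $\Z_k$. When we consider $P(p_n)$, we use $\Z_k^\times$ instead and count only the critical points that are units. We write $\Unif$ for the uniform probability measure on a ball.

\begin{lemma}\label{le_measure}
Let $A$ be the exact power of $p$ dividing $k$. Then $\mu_p$ is a finite sum, with positive rational coefficients, of uniform measures on balls and of measures
\begin{equation}\label{eq_sing}
\sum_{i\ge0}A^{-i}\Unif\big(\beta+A^{ei}(z+A^r\Z_p)\big),\qquad z\in\Z_p\setminus A^r\Z_p.
\end{equation}
Here $\beta=P(\xi)$ for a critical point $\xi$, and $e-1$ is the multiplicity of $\xi$ as a zero of $P'$. Every critical point contributes at least one such term.
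\end{lemma}

\begin{proof}
Around any point $\xi$ we have $P(\xi+t)=P(\xi)+\lambda t^e+\cdots$ with $\lambda\ne0$ and $e\ge1$. On a small ball $p^n\Z_p$ this equals $P(\xi)+\lambda\varphi(t)^e$, where the power series $\varphi(t)=t+\cdots$ is an isometry of the ball onto itself. By compactness, the domain is a finite disjoint union of such balls $\xi+p^n\Z_p$, and every critical point is one of the centres.

If $e=1$, the image measure is uniform on a ball. If $e\ge2$, the shell $p^n(A^i\Z_p\setminus A^{i+1}\Z_p)$ has mass proportional to $A^{-i}$. Its image under $t\mapsto\lambda t^e$ is that of the shell $i=0$, dilated by $A^{ei}$. By the case $e=1$, the latter image is a finite rational combination of uniform measures on balls not containing $0$.
\end{proof}

In particular, $\mu_p$ is absolutely continuous. Away from the critical values its density is rational and locally constant.

\begin{proof}[Proof of Theorems~\ref{th_poly} and~\ref{th_PS}]
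Let $f$ be synchronizing. The residue classes modulo $k^L$ whose digits avoid the synchronizing word have total $\mu$-measure $o(1)$ as $L\to\infty$, and $f$ is constant on every other class. So $f(P(n))$ has mean $\int f\,d\mu$ on every progression with modulus coprime to $k$. The same approximation gives computable upper and lower bounds converging to this integral.

For primitive and prolongable $a$, Proposition~\ref{pr_dec} and Theorem~\ref{th_sum} now give
\begin{equation}\label{eq_formula}
d(a(P(n)),\alpha)=\E_{j\in\Z/h\Z}\int f_{P(j)}\,d\mu.
\end{equation}
By partial summation and the prime number theorem in progressions, the same holds along $P(p_n)$, with $j$ restricted to the units modulo $h$. Both subsequences are regularly varying and eventually increasing, so Proposition~\ref{pr_transfer} yields Theorem~\ref{th_poly}.

The sequences $\floor{n^c}$ and $\floor{p_n^c}$ are equidistributed modulo every integer (see \cite{BKMST} for the primes). The same argument shows that each component has the same densities along them as along $\N$. We apply Proposition~\ref{pr_transfer} to all three subsequences.
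\end{proof}

\section{Rationality of the densities}\label{sec_rat}

By \eqref{eq_formula} and Proposition~\ref{pr_transfer}, every density along $P(n)$ or $P(p_n)$ is a rational linear combination of integrals $\int f\,d\mu$, with $f$ synchronizing and rational-valued. Conversely, such an integral is a rational combination of the densities of the values of $f$. It therefore suffices to study these integrals. We may replace $k$ by a power at any time.

\subsection{Harmless critical points}

\begin{proof}[Proof of (i) of Theorem~\ref{th_rat}]
Uniformly random digits define a Markov chain on the states of a synchronizing automaton. Its stationary distribution is unique, and hence rational. The mean of $f$ over the elements of $\Z_k$ ending in a word $\bw$ is obtained by reading $\bw$ from this distribution. So this mean is rational and depends only on the class of $\bw$. If there are no critical points, the claim follows from Lemma~\ref{le_measure}.

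Otherwise $k=A$ is a power of $p$. It suffices to show that the mean of $f$ over the $i$-th ball in \eqref{eq_sing} is eventually periodic in $i$. If every base-$p$ word occurs in $\beta$, then so does every base-$k$ word, as one sees by concatenating copies of it at all possible offsets. Then $f$ is constant near $\beta$.

If $\beta\in\Q$, its digits are eventually periodic. The $i$-th ball is given by the last $ei$ digits of $\beta$, preceded by a word of length $r$ that is eventually periodic in $i$. The class of the whole word is then eventually periodic as well.
\end{proof}

\subsection{Irrational densities}

\begin{proof}[Proof of (ii) of Theorem~\ref{th_rat}]
Let $\xi\in\Z_p$ be a critical point that is not harmless, and put $\beta=P(\xi)$. Write $k=AB$, with $A$ a power of $p$ and $p\nmid B$. If $B=1$, then $\beta$ is irrational, and after replacing $k$ by a power we may assume that $\beta$ omits some digit $\mathsf d\ne0$.

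Every $y\in\Z_p$ has a unique expansion
\[
y=\sum_{j\ge0}\epsilon_j(y)k^j,\qquad\epsilon_j(y)\in\mathcal D=\{0,\dots,A-1\}.
\]
The first $j$ digits correspond bijectively to $y\bmod A^j$.

\smallskip
\emph{Step 1: localization.} We choose a class $x_0+k^{j_0}\Z_k$, with $0\le x_0<k^{j_0}$ and $j_0$ large, whose $\Z_p$-component contains $\beta$. If $B>1$, we require that $\prod_{p'\mid B}\mu_{p'}$ has constant positive density on its $\Z_B$-component. If moreover $\beta\in\Q$, we require that this component does not contain $\beta$.

Put $\beta'=(\beta-x_0)/k^{j_0}\in\Z_p$. Then $(\epsilon_j(\beta'))$ is not eventually periodic. Otherwise the series $x_0+k^{j_0}\sum\epsilon_j(\beta')k^j$ would have the same rational sum in every $\Z_{p'}$ with $p'\mid k$. This sum would be $\beta$, contrary to our choices.

We restrict $\mu$ to the chosen class and use the coordinate $x\in\Z_k$ in $x_0+k^{j_0}x$. By Lemma~\ref{le_measure} we obtain the product of the Haar measure on $\Z_B$ and a measure
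\[
\mu'=\gamma_0\Unif(\Z_p)+\sum_{z\in\mathcal Z}\gamma_z\sum_{i\ge0}A^{-i}\Unif(\mathcal B_{i,z}),\qquad\mathcal B_{i,z}=\beta'+A^{ei}(z+A^r\Z_p).
\]
Here $\mathcal Z\subset\Z_p$ is finite and non-empty, and the $\gamma_z$ are positive rationals. Only one exponent $e\ge2$ occurs, by the assumption on multiplicities. On $\mathcal B_{i,z}$ the digits of index less than $ei$ are those of $\beta'$. The next $r$ digits are constant, and the others are independent and uniform.

\smallskip
\emph{Step 2: reading the digits of $\beta'$.} Fix a large $m$. For $\bw=(w_0,\dots,w_{m-1})\in\mathcal D^m$ put
\[
g_{j,\bw}(y)=\ind_{[(\epsilon_j(y),\dots,\epsilon_{j+m-1}(y))=\bw]}-A^{-m}.
\]
If $B=1$, we multiply this function by $\ind_{[\epsilon_{j+m}(y)=\mathsf d]}$. Its mean vanishes on $\Z_p$, and on $\mathcal B_{i,z}$ for $ei+r\le j$. Hence
\[
\Gamma_j(\bw):=A^{\floor{j/e}}\int g_{j,\bw}\,d\mu'=\sum_z\gamma_z\sum_{i:\,ei+r>j}A^{\floor{j/e}-i}\int g_{j,\bw}\,d\Unif(\mathcal B_{i,z}).
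\]
The terms with $ei>j+m$ form a geometric series. The others are bounded in number, size and denominator. Thus $\Gamma_j(\bw)$ lies in a finite set of rationals independent of $j$.

In the following two bounds the constants do not depend on $m$. If $w_0\ne\epsilon_j(\beta')$, the pattern $\bw$ has probability $0$ on $\mathcal B_{i,z}$ for $ei>j$, and at most $A^{r-m}$ for $ei\le j$. So
\[
\Gamma_j(\bw)\le O(A^{-m}).
\]
On the other hand, take the largest $i$ with $ei+r\le j+m$. On $\mathcal B_{i,z}$ some pattern $\bw$, together with the digit $\mathsf d$ if $B=1$, has probability at least $A^{-e}$. So for some $c_1>0$,
\[
\max_\bw\Gamma_j(\bw)\ge c_1A^{-m/e}-O(A^{-m}).
\]
Since $e\ge2$ and $m$ is large, every maximizing pattern has $w_0=\epsilon_j(\beta')$. By Step 1, there is therefore a pattern $\bw$ for which $(\Gamma_j(\bw))_j$ is not eventually periodic.

\smallskip
\emph{Step 3: the automatic sequence.} Let $T>m+r$ be a large multiple of $e$. Choose a residue class $\mathcal J$ of non-negative integers modulo $T$ along which $\Gamma_j(\bw)$ is not eventually periodic.

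We define $f$ to be $0$ outside $x_0+k^{j_0}\Z_k$. Inside this class we read the ordinary base-$k$ digits of $x$, starting from the least significant one, until a stopping place. If $B>1$, we stop at the first digit outside $\mathcal D$. If $B=1$, we stop at the first digit $\mathsf d$ with index in $\mathcal J+m$. If we stop at index $j+m$ with $j\in\mathcal J$, the value of $f$ is $1-A^{-m}$ or $-A^{-m}$, according as the preceding $m$ digits form $\bw$ or not. In all other cases the value is $0$.

This rule needs only bounded memory, so $f$ is automatic. It is synchronizing, because a sufficiently long run of the digit $k-1$ (respectively $\mathsf d$) makes all higher digits irrelevant.

Let $B>1$ and condition on the $\Z_p$-component $y$ of $x$. The first $n$ digits of $x$ lie in $\mathcal D$ if and only if $x\equiv\sum_{j<n}\epsilon_j(y)k^j$ modulo $B^n$. This has probability $B^{-n}$, and these digits are then the $\epsilon_j(y)$. Hence
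\[
\int f\,d\mu=(1-1/B)\sum_{j\in\mathcal J}B^{-j-m}\int g_{j,\bw}\,d\mu'.
\]

Let $B=1$. Then $f$ is the sum over $j\in\mathcal J$ of $g_{j,\bw}$ times the indicator function of no earlier stop. This indicator depends only on digits of index less than $j-r$. So the product still has mean $0$ on $\Z_p$ and on the balls with $ei+r\le j$. On the other balls the indicator equals $1$, because $\beta'$ omits $\mathsf d$. Hence $\int f\,d\mu=\sum_{j\in\mathcal J}\int g_{j,\bw}\,d\mu'$.

In both cases $\int f\,d\mu$ is a non-zero rational multiple of
\[
\sum_{n\ge0}\Gamma_{j_1+nT}(\bw)\,(A^{T/e}B^T)^{-n},\qquad j_1=\min\mathcal J.
\]
We clear the denominators of the coefficients and add a constant to make them non-negative. For large $T$ they are then digits in base $A^{T/e}B^T$. They are not eventually periodic, so the sum is irrational.
\end{proof}

Corollary~\ref{cor_pow} follows, since the only zero of $dx^{d-1}$ is $0$, which is not a unit and has critical value $0$. We finish with an explicit instance.

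\begin{example}\label{ex_six}
For $\alpha\in\{0,1,2\}$ put $a(n)=\alpha$ if the base-$6$ expansion of $n$ ends in $w\,\alpha\,\bv\,213$ with $w\in\{3,4,5\}$ and $\bv\in\{0,1,2\}^*$. Otherwise put $a(n)=*$. Note that $[213]_6=81$, and define $\epsilon_j\in\{0,1,2\}$ by
\[
81+\sum_{j\ge3}\epsilon_j6^j=0\quad\text{in }\Z_3.
\]
The same series is odd in $\Z_2$, so $(\epsilon_j)$ is not eventually periodic.

The squares of $2$-adic units are uniform on $1+8\Z_2$. The squares of the elements of valuation $i\ge2$ in $\Z_3$ have mass $2\cdot3^{-i-1}$ and are uniform on $6^{2i}(1+3\Z_3)$. In an expansion as above, they have the digits $\epsilon_j$ for $j<2i$, then the digit $\epsilon_{2i}+1\bmod3$, and then uniform digits. Arguing as in Step 3, we find
\[
d(a(n^2),\alpha)\in\Q+\frac16\sum_{i\ge2}\frac{4\cdot\ind_{[\epsilon_{2i}+1\equiv\alpha\bmod3]}+2\cdot\ind_{[\epsilon_{2i}=\alpha]}+\ind_{[\epsilon_{2i+1}=\alpha]}}{12^i}.
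\]
If this were rational for two values of $\alpha$, then $(\epsilon_j)$ would be eventually periodic. So at least two of these three densities are irrational.
\end{example}

\end{document}
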